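# The Bethe approximation is asymptotically exact for ferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every attractive (log-supermodular) graphical model with $n$ variables, $r$ states and girth at least $g$ satisfies
$$Z_B\le Z\le e^{80(\log r)^2n/g}\,Z_B,$$
where $\log Z_B$ is the optimal value of the Bethe variational problem. There is no assumption on temperature, external fields, degrees or factor sizes, and the order $n/g$ is optimal. For Ising models at any fixed temperature, the error is exponentially small in $g$. We deduce that global Bethe optimizers approximate the true marginals outside a small set of external fields. We also prove the Bethe prediction of Dembo, Montanari and Sun on all uniformly sparse locally tree-like graphs, both for the ferromagnetic Potts model and for the ferromagnetic Ising model with fields of arbitrary signs. On sparse Erdős–Rényi graphs this gives the replica symmetric formula for the Potts and random field Ising models at all temperatures.

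## 1. Introduction

### 1.1 The problem

Let $V$ be a set of $n$ variables with values in $[r]=\{1,\dots,r\}$, where $r\ge2$. A graphical model is a finite family of factors $\psi_\alpha:[r]^{\partial\alpha}\to[0,\infty)$, with $\emptyset\ne\partial\alpha\subseteq V$. Factors on one variable represent external fields. Put
$$Z=\sum_x\prod_\alpha\psi_\alpha(x_{\partial\alpha}),\qquad \mu(x)=Z^{-1}\prod_\alpha\psi_\alpha(x_{\partial\alpha}),$$
and assume $Z>0$.

A system of *beliefs* $\tau$ consists of laws $\tau_v$ on $[r]$ and $\tau_\alpha$ on $[r]^{\partial\alpha}$ such that $\tau_v$ is the $v$-marginal of $\tau_\alpha$ whenever $v\in\partial\alpha$. Let $d_v$ be the number of factors containing $v$, and let $H$ denote entropy, with natural logarithms. Define
$$H_B(\tau)=\sum_\alpha H(\tau_\alpha)-\sum_v(d_v-1)H(\tau_v),$$
$$F(\tau)=\sum_\alpha \mathbb E_{\tau_\alpha}\log\psi_\alpha+H_B(\tau),\qquad \log Z_B=\max_\tau F(\tau).$$

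Maximizing $F$ is the Bethe variational problem. Its interior stationary points are the fixed points of belief propagation (BP) [YFW]. For positive pairwise models, Khoo, Tang and Toh [KTT] proved that its local optima are interior and gave an algorithm that converges to a stationary point. We address the question behind such algorithms: **when does the Bethe variational problem give the right answer?**

A model is *attractive* if every factor satisfies
$$\psi_\alpha(x\vee y)\,\psi_\alpha(x\wedge y)\ge\psi_\alpha(x)\,\psi_\alpha(y).$$
Zeros are allowed, and external fields are unrestricted. Examples include ferromagnetic Ising models with arbitrary fields, convex gradient models, the Widom–Rowlinson model, and the bipartite hard-core model (after reversing the order on one side).

A *cycle of length $k$* is an alternating cyclic sequence of $k\ge2$ distinct variables and $k$ distinct factors in which each factor contains its two neighbours. For pairwise models on graphs this is the usual notion.

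### 1.2 Previous results

Ruozzi proved $Z_B\le Z$ for binary attractive models [R1] and for ferromagnetic Potts models with a uniform field [R2]. Beyond uniqueness-type regimes, matching upper bounds on locally tree-like graphs were known in the following cases.

- **Ising models with fields of one sign.** This is due to Dembo and Montanari [DM], and to Dembo, Montanari and Sun [DMS] for general tree limits. The latter paper formulates the general Bethe prediction and proves it for Potts models in part of the parameter range.
- **Regular tree limits.** See [DMSS, BBC, CH] for Potts and random-cluster models, and [SS] for two-spin models on bipartite graphs.
- **Potts models that reduce to the first case.** Bencs, Borbényi and Csikvári [BBC] and Can and van der Hofstad [CH] reduce the Potts model to an Ising model with degree-dependent fields. The case where these fields have one sign is solved in [CH], which leaves mixed signs open.

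More recently, Montanari and Ren [MR] proved locality of the Ising free energy under a spectral high-temperature condition. Liu and Yin [LY] gave subexponential counting algorithms for log-supermodular models, using a different variational principle. Optimal worst-case bounds on the Bethe error are known for the permanent [AR], including their dependence on girth [P].

To my knowledge, even $\log Z=\log Z_B+o(n)$ was open for the random field Ising model on graphs of bounded degree and diverging girth, and for the Potts model on Erdős–Rényi graphs at general temperature.

### 1.3 New results for finite graphs

**Theorem 1.** *Let the model be attractive, let $g\ge2$ be an integer, and let $S\subseteq V$ meet every cycle of length less than $g$. Then*
$$0\le\log Z-\log Z_B\le |S|\log r+80(\log r)^2\,\frac ng .$$

For each $r$ the order $n/g$ is optimal. Indeed, $n/g$ disjoint $g$-cycles of equality constraints have $Z=r^{n/g}$ and $Z_B=1$.

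**Theorem 2.** *Consider the Ising weight $\exp(\sum_{uv}J_{uv}\sigma_u\sigma_v+\sum_vh_v\sigma_v)$, with $\sigma_v=\pm1$, on a graph of girth at least $g\ge60$. If $0\le\tanh J_{uv}\le\theta$ on every edge, then for all real fields $h_v$,*
$$0\le \log Z-\log Z_B\le45\,n\,\theta^{g/20}.$$

No relation between $\theta$ and the degrees is required.

The ferromagnetic $q$-state Potts model has weight
$$\exp\Big(\beta\sum_{uv}1\{x_u=x_v\}+B\sum_v1\{x_v=1\}\Big),\qquad \beta,B\ge0.$$
For $q\ge3$ and $\beta>0$ it is not attractive. Put $y=e^\beta-1$. Its *two-state reduction* [BBC, CH] is the attractive model with
$$\psi_v=(e^B,\ q-1),\qquad \psi_{uv}=\begin{pmatrix}1+y&1\\1&1+\frac y{q-1}\end{pmatrix}.\tag{1}$$
Superscripts $P$ and $(2)$ refer to the Potts model and to this reduction.

**Theorem 3.** *With $S$ and $g$ as in Theorem 1,*
$$Z_B^{(2)}\le Z_B^P\le Z^P\le (e^{39}q)^{|S|+n/g}\,Z_B^{(2)}.$$

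For positive binary pairwise attractive models, $\log Z_B$ can be approximated to any additive accuracy in time polynomial in the size, the interaction strengths and the inverse accuracy [WJ]. So in the Ising and Potts cases these bounds concern an efficiently computable quantity.

The next result concerns inference. Let $\mu_s$ be the model with an extra factor $e^{sx_v}$ at every variable.

**Theorem 4.** *In the setting of Theorem 1, write its upper bound as $\varepsilon n$, and let $\gamma>0$. For all $s\in\mathbb R$ outside a set of Lebesgue measure at most $8(r-1)\varepsilon/\gamma^2$, every global maximizer $\tau$ of the Bethe functional of $\mu_s$ satisfies*
$$\frac1n\sum_v\|\tau_v-(\mu_s)_v\|_{\rm TV}\le\gamma .$$

An exceptional set is unavoidable, because at phase coexistence the true marginals are mixtures over phases.

### 1.4 New results in the thermodynamic limit

Let $G_n$ be a possibly random graph on $n$ vertices, marked with positive vertex weights $\psi_v$ and positive symmetric edge weights $\psi_{uv}$. Let $o$ be a uniform vertex, and put
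$$\Lambda_o=\|\log\psi_o\|_\infty+\sum_{v\sim o}\big(1+\|\log\psi_{ov}\|_\infty\big).$$
Call the sequence *uniformly sparse and locally tree-like* if $\Lambda_o$ is uniformly integrable and $(G_n,o)$ converges in law, in the local topology, to a random marked tree $(T,o)$.

Following [DMS], a *BP fixed point* assigns a probability vector $m_{u\to v}$ to each directed edge, as a measurable function of $(T,u,v)$, so that almost surely
$$m_{u\to v}(x)\propto\psi_u(x)\prod_{w\sim u,\,w\ne v}\hat m_{w\to u}(x),\qquad \hat m_{w\to u}(x)=\sum_{x'}\psi_{uw}(x,x')m_{w\to u}(x').$$
Its Bethe free energy is
$$\Phi(m)=\mathbb E\Big[\log z_o-\frac12\sum_{v\sim o}\log z_{ov}\Big],$$
where
$$z_o=\sum_x\psi_o(x)\prod_{v\sim o}\hat m_{v\to o}(x),\qquad z_{ov}=\sum_xm_{o\to v}(x)\hat m_{v\to o}(x).$$

**Theorem 5 (the Bethe prediction).** *Let $G_n$ be uniformly sparse and locally tree-like. For attractive two-state models, and for the Potts model with any integer $q\ge2$ and any $\beta,B\ge0$,*
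$$\lim_{n\to\infty}\frac1n\mathbb E\log Z(G_n)=\max\{\Phi(m):m\text{ is a BP fixed point}\}.$$
*The Potts limit equals the limit for the reduction (1).*

On Erdős–Rényi graphs the formula takes the form used in physics. Fix a positive symmetric attractive $2\times2$ edge weight, and take i.i.d. vertex weights with $\mathbb E\|\log\psi_o\|_\infty<\infty$. Given a law $\pi$ on probability vectors, take $m_1,m_2,\ldots\sim\pi$, $d\sim\mathrm{Poisson}(c)$ and $\psi_o$, all independent. Let $\mathsf B\pi$ be the law of the probability vector proportional to $\psi_o\prod_{i\le d}\hat m_i$, and set
$$\mathcal P(\pi)=\mathbb E\log\sum_x\psi_o(x)\prod_{i\le d}\hat m_i(x)-\frac c2\,\mathbb E\log\sum_xm_1(x)\hat m_2(x).$$

**Theorem 6 (the replica symmetric formula).** *On $G(n,c/n)$,*
$$\lim_{n\to\infty}\frac1n\mathbb E\log Z=\max\{\mathcal P(\pi):\mathsf B\pi=\pi\}.$$
*This includes the random field Ising model and, with the weights (1), gives the Potts free energy.*

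### 1.5 Method

We first reveal $O(n/g)$ spins, as in the pinning method [Mo, CP1, JKR]. This reduces the expected variance of the total spin to $O(ng)$. We then reveal the remaining spins one at a time and track the difference between the true entropy and the Bethe entropy.

The main new observation is that each change in this difference is bounded by the number of independent cycles in the level sets of $v\mapsto I(X_v;X_w)$, where $w$ is the revealed variable. Small level sets contain few cycles because the girth is large. Large level sets are rare because positive correlations cannot cancel in the variance of the total spin. Positivity was used in a related way by Chatterjee [C] to rule out replica symmetry breaking.

## 2. Proof of Theorem 1

### 2.1 The lower bound

Ruozzi [R1] proved that every $k$-fold cover of a binary attractive model has partition function at most $Z^k$. Vontobel [V] proved that, for any model, $Z_B$ is the limit superior of the $k$th root of the average partition function of its $k$-fold covers.

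For general $r$, encode $x_v$ by the bits $1\{x_v>i\}$, $1\le i<r$. The valid codes form a sublattice. Extend each factor by zero, and add the indicator of validity as a factor at each $v$. The result is a binary attractive model, and covers of the original model are encoded by covers of this one. Hence $Z_B\le Z$.

### 2.2 Small sets contain few cycles

Fix an integer $\ell\ge1$ with $4\ell<g$. Put
$$e(A)=\sum_\alpha(|\partial\alpha\cap A|-1)_+,\qquad \phi(N)=N\big((N/\ell)^{1/\ell}-1\big)_+ .$$

**Lemma 7.** *Every nonempty $A\subseteq V\setminus S$ satisfies $1+e(A)-|A|\le\phi(|A|)$.*

*Proof.* For each factor $\alpha$, draw a path through $\partial\alpha\cap A$. This gives a multigraph on $A$ with $e(A)$ edges. Any cycle in it uses at least two factors. Merging consecutive edges that come from the same factor gives a closed non-backtracking walk in the factor graph. That walk contains a cycle on a subset of the same variables. Hence the multigraph has girth greater than $4\ell$.

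It remains to show that a graph with $N\ge1$ vertices and girth greater than $4\ell$ has at most $\kappa N-1$ edges, where $\kappa=\max\{1,(N/\ell)^{1/\ell}\}$. We use the standard ball-growing argument.

Let $n_k$ be the size of the ball of radius $k$ about a fixed vertex. If $n_\ell\le\ell$, then $n_{k+1}=n_k$ for some $k<\ell$. Otherwise $n_{2\ell}/n_\ell\le N/\ell$. In both cases, $n_{k+1}\le\kappa n_k$ for some $k\le2\ell-1$.

The edges meeting the ball of radius $k$ form a tree on the ball of radius $k+1$, since an extra edge would close a cycle of length at most $2k+2\le4\ell$. There are therefore at most $\kappa n_k-1$ of them. Delete the ball of radius $k$. By induction, at most $\kappa(N-n_k)$ edges remain. ∎

### 2.3 Revealing one spin

For a law $\nu$ on $[r]^V$, put $D(\nu)=H(\nu)-H_B(\nu)$, where $H_B$ is evaluated at the marginals of $\nu$. Note that $D$ vanishes on point masses.

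**Lemma 8.** *Let $X\sim\nu$ with $X_S$ deterministic, and let $w\in V$. Put $a_v=I(X_v;X_w)$ and $A_t=\{v:a_v>t\}$. Then*
$$D(\nu)-\mathbb E\,D\big(\nu(\cdot\mid X_w)\big)\le\int_0^{a_w}\big(1+e(A_t)-|A_t|\big)\,dt\le\int_0^\infty\phi(|A_t|)\,dt.\tag2$$

*Proof.* The left side equals
$$H(X_w)-\sum_\alpha I(X_{\partial\alpha};X_w)+\sum_v(d_v-1)a_v .$$
We have $H(X_w)=a_w=\max_va_v$ and $I(X_{\partial\alpha};X_w)\ge\max_{v\in\partial\alpha}a_v$. So the left side is at most
$$a_w+\sum_\alpha\Big(\sum_{v\in\partial\alpha}a_v-\max_{v\in\partial\alpha}a_v\Big)-\sum_va_v ,$$
which equals the first integral. For $0\le t<a_w$, the set $A_t$ is nonempty and avoids $S$, so Lemma 7 applies. ∎

### 2.4 Revealing all spins

Fix an integer $L\ge1$. Taking disjoint copies of the model multiplies $n$, $|S|$, $\log Z$ and $\log Z_B$ by the number of copies. We may therefore assume that $L$ divides $n$.

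Let $X\sim\mu$ and $M=\sum_vX_v$. Sample $n/L$ variables uniformly with replacement. Given $X$, the sum of their values multiplied by $L$ has mean $M$ and variance at most $(r-1)^2nL/4$. Conditional expectation minimizes mean square error. So, after fixing a good sample and adjoining $S$, we obtain a set $R\supseteq S$ with
$$|R|\le|S|+n/L,\qquad \mathbb E\operatorname{Var}(M\mid X_R)\le(r-1)^2nL/4.\tag3$$

Enumerate $V$ as $w_1,\dots,w_n$. Let $\nu_j$ be the conditional law of $X$ given $X_R,X_{w_1},\dots,X_{w_j}$. Put
$$a_v^j=I_{\nu_{j-1}}(X_v;X_{w_j}),\qquad N_j(t)=\#\{v:a^j_v>t\}.$$
The chain rule for entropy gives
$$\log Z=H(\mu)+\sum_\alpha\mathbb E_\mu\log\psi_\alpha=H(X_R)+\mathbb E\big[F(\nu_0)+D(\nu_0)\big].$$
Here $F(\nu_0)\le\log Z_B$, and $D(\nu_n)=0$. Summing (2) over the steps yields
$$\log Z-\log Z_B\le\Big(|S|+\frac nL\Big)\log r+\mathbb E\sum_{j=1}^n\int_0^\infty\phi(N_j(t))\,dt.\tag4$$

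### 2.5 Large level sets are rare

The next lemma is the only place where the upper bound uses attractiveness. Define
$$\Gamma(u)=\mathbb E\sum_j\int_0^\infty(N_j(t)-u)_+\,dt .$$

**Lemma 9.** *For $u\ge1$,*
$$\Gamma(u)\le n\min\Big\{\log r,\ \frac{r^2}2\sqrt{L/u}\Big\}.$$

*Proof.* The chain rule gives $\sum_j\mathbb E a_v^j=H(X_v\mid X_R)\le\log r$. This proves the first bound.

For the second, fix a step $j$ and work under $\nu=\nu_{j-1}$. Write
$$W=X_{w_j},\qquad f_v(W)=\mathbb E_\nu[X_v\mid W],\qquad c_v=\sqrt{\operatorname{Var}_\nu f_v(W)}.$$
The law $\nu$ is log-supermodular, and it remains so when conditioned on $W\in\{i,i'\}$. By the FKG inequality [FKG], increasing functions are nonnegatively correlated under such a law. Hence $\nu(\cdot\mid W=i)$ increases stochastically with $i$.

*Step 1: the influences do not cancel.* By monotonicity,
$$f_v(W)=\text{const}+\sum_{i<r}\lambda_{vi}1\{W>i\}\qquad\text{with }\lambda_{vi}\ge0.$$
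Let $s_i$ be the standard deviation of $1\{W>i\}$, and let $\lambda_i=\sum_v\lambda_{vi}$. The triangle inequality gives $\sum_vc_v\le\sum_i\lambda_is_i$. The indicators are nonnegatively correlated, so $\operatorname{Var}\sum_vf_v(W)\ge\sum_i\lambda_i^2s_i^2$. By Cauchy–Schwarz,
$$\Big(\sum_vc_v\Big)^2\le(r-1)\operatorname{Var}_\nu\mathbb E_\nu[M\mid W].$$
Summing over the steps, by orthogonality of martingale increments and (3),
$$\mathbb E\sum_j\Big(\sum_vc_v^j\Big)^2\le(r-1)^3nL/4.\tag5$$

*Step 2: from variance to information.* Let $p,p'$ be stochastically ordered laws on $[r]$. A monotone coupling shows that $\|p-p'\|_{\rm TV}$ is at most the absolute difference of their means. Also $\|p-p'\|_2^2\le2\|p-p'\|_{\rm TV}^2$. Apply this to the conditional laws of $X_v$ at two independent copies of $W$. With $p_x=\nu(X_v=x\mid W)$, we get
$$\sum_x\operatorname{Var}p_x\le2c_v^2.$$

Let $\eta(p)=-p\log p$. For $\epsilon>0$, define
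$$\rho(p)=\begin{cases}p\log(\epsilon/p)+p^2/(2\epsilon),&p\le\epsilon,\\ \epsilon/2,&p\ge\epsilon.\end{cases}$$
Differentiation shows that $\rho$ is concave, that $0\le\rho\le\epsilon/2$, and that $\eta(p)-\rho(p)+p^2/(2\epsilon)$ is convex. Since $a_v=\sum_x[\eta(\mathbb Ep_x)-\mathbb E\eta(p_x)]$, Jensen's inequality gives
$$a_v\le b_v+\frac{c_v^2}\epsilon,\qquad\text{where } b_v=\sum_x\big[\rho(\mathbb Ep_x)-\mathbb E\rho(p_x)\big]\ge0.\tag6$$
The expectations of the $b_v^j$ telescope in $j$. Therefore
$$\mathbb E\sum_j\sum_vb_v^j\le nr\epsilon/2.\tag7$$

*Step 3: discarding the largest influences.* Let $k=\lfloor u\rfloor\ge u/2$. If $k\ge n$, then $\Gamma(u)=0$. Otherwise let $Q$ consist of $k$ variables with the largest $c_v$. Then
$$\sum_{v\notin Q}c_v^2\le\frac1k\Big(\sum_{v\in Q}c_v\Big)\Big(\sum_{v\notin Q}c_v\Big)\le\frac1{2u}\Big(\sum_vc_v\Big)^2 .$$
Moreover $\int_0^\infty(N_j(t)-u)_+\,dt\le\sum_{v\notin Q}a_v$. Combining these with (5)–(7),
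$$\Gamma(u)\le\frac{nr\epsilon}2+\frac{(r-1)^3nL}{8u\epsilon}.$$
Taking $\epsilon=\frac r2\sqrt{L/u}$ completes the proof. ∎

### 2.6 Conclusion

Point masses are admissible beliefs, so $Z\le r^nZ_B$. This proves Theorem 1 when $g\le80\log r$.

Otherwise take $L=\ell=\lfloor(g-1)/4\rfloor$. Then $\ell\ge g/5>16\log r$, so $\ell\ge12$ and $(1+1/\ell)r^{4/\ell}<1.4$. Taylor's formula at $\ell$ gives, for all $N\ge0$,
$$\phi(N)=\frac{(N-\ell)_+}\ell+\frac{1+1/\ell}\ell\int_1^\infty(N-\ell z)_+\,z^{1/\ell-1}\,dz .$$
By Lemma 9, the last term of (4) is at most
$$\frac n\ell\Big[\log r+\Big(1+\frac1\ell\Big)\int_1^\infty\min\Big\{\log r,\frac{r^2}{2\sqrt z}\Big\}z^{1/\ell-1}\,dz\Big].$$
Splitting at $z=r^4$ bounds the integral by $r^{4/\ell}\big(4(\log r)^2+(1-2/\ell)^{-1}\big)$. Hence
$$\log Z-\log Z_B-|S|\log r\le\frac n\ell\Big[2\log r+1.4\big(4(\log r)^2+1.2\big)\Big]\le\frac{16n(\log r)^2}\ell .$$
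Since $\ell\ge g/5$, Theorem 1 follows. ∎

## 3. Proof of Theorem 2

Assume $0<\theta<1$, the other cases being trivial. Code the spins by $\{1,2\}$ and run the process of Section 2.4 with $S=\emptyset$. Put $\ell=\lfloor(g-1)/4\rfloor$, $k=2\ell-1$ and $\delta=\theta^k$.

Consider a step that reveals $W=X_w$, and a vertex $u$ with $\operatorname{dist}(u,w)>k$. The conditional mean of $X_u$, given all spins at distance at least $k$ from $u$, depends only on the sphere of radius $k$. It is computed in an Ising model on a tree.

In that model the spins along a path form a Markov chain. Flipping one spin changes the conditional law of the next, in total variation, by
$$\tfrac12[\tanh(h+J)-\tanh(h-J)]\le\tanh J$$
for some effective field $h$, or by zero if the next spin has already been revealed. So flipping one spin on the sphere changes the conditional mean of $X_u$ by at most $\delta$. A monotone coupling of $\nu(\cdot\mid W=1)$ and $\nu(\cdot\mid W=2)$ now gives
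$$c_u\le\delta\sum_vc_v .$$

Let $t_j$ be the maximum of $a_u^j$ over such $u$, or zero if there is none. By (5)–(7),
$$\mathbb E\sum_jt_j\le\inf_{\epsilon>0}\Big(n\epsilon+\frac{\delta^2nL}{4\epsilon}\Big)=n\delta\sqrt L .$$
For $t\ge t_j$, the set $A_t$ lies in the ball of radius $k$ about $w$, which induces a tree. The first integrand in (2) is then nonpositive. So the $j$th integral in (4) may be restricted to $t<t_j$.

For $z>0$, define
$$\omega(z)=\mathbb E\sum_j\int_0^{t_j}1\{N_j(t)>z\}\,dt.$$
We have $\omega(z)\le n\delta\sqrt L$, and also $\omega(z)\le(2/z)\Gamma(z/2)$. Using Lemma 9 for $z\ge2$, and the first bound for $z<2$, we get
$$\omega(z)\le n\sqrt L\,\min\{\delta,\,6z^{-3/2}\}.$$
Since $\phi(N)\le N^{5/4}$, splitting the next integral at $z=\delta^{-2/3}$ gives
$$\log Z-\log Z_B\le\frac{n\log2}L+\int_0^\infty\tfrac54z^{1/4}\omega(z)\,dz\le\frac{n\log2}L+31\,n\sqrt L\,\delta^{1/6}.$$
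With $L=\lceil\delta^{-1/9}\rceil$, this is at most $45n\delta^{1/9}$. Finally, $k\ge g/2-3\ge9g/20$. ∎

## 4. Proof of Theorem 3

We first recall the comparison from [BBC, CH]. Expanding the edge weights gives
$$Z^P=\sum_{A\subseteq E}y^{|A|}\prod_C\big(e^{B|C|}+q-1\big),$$
$$Z^{(2)}=\sum_{A\subseteq E}y^{|A|}\prod_C\big(e^{B|C|}+(q-1)^{|C|-e_C}\big).$$
Here $C$ runs over the components of $(V,A)$, and $e_C$ is the number of edges of $C$.

The two factors agree when $C$ is a tree. Otherwise their ratio lies in $[1,q]$. A component containing a cycle either meets $S$ or has at least $g$ vertices. Therefore
$$Z^{(2)}\le Z^P\le q^{|S|+n/g}Z^{(2)}.$$
Together with Theorem 1 and $80(\log2)^2<39$, this gives the last inequality of Theorem 3. The middle inequality is Ruozzi's theorem [R2].

For the first inequality, take two-state beliefs. Split state $2$ uniformly among the colours $2,\dots,q$, both at vertices and in mixed pairs. Split the pair $(2,2)$ in proportion to the Potts edge weight. By symmetry, the result is a system of Potts beliefs.

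Write $F$ as the sum of the vertex terms $\mathbb E\log\psi_v+H(\tau_v)$ and the edge terms $\mathbb E\log\psi_{uv}-I(\tau_{uv})$, where $I$ is mutual information. At a vertex, state $2$ gains entropy $\log(q-1)$. On an edge, the split pair $(2,2)$ contributes the logarithm of its average weight, which is $\log(1+y/(q-1))$. These are exactly the weights in (1), so $F$ is unchanged. ∎

## 5. Proof of Theorem 4

Fix $s$ and a maximizer $\tau$. Choose sets $A_v\subseteq[r]$ with
$$\tau_v(A_v)-(\mu_s)_v(A_v)=\|\tau_v-(\mu_s)_v\|_{\rm TV},$$
and put $Y=\sum_v1\{X_v\in A_v\}$. For $\delta>0$, let $\mu'\propto e^{\delta Y}\mu_s$, with partition function $Z'$. This model is attractive. By convexity of the log-partition function and Theorem 1,
$$\delta\,\mathbb E_{\mu'}Y\ge\log Z'-\log Z_s\ge\log Z'_B-\log Z_{s,B}-\varepsilon n\ge\delta\sum_v\tau_v(A_v)-\varepsilon n .$$

The functions $M\pm Y$ are increasing. By FKG, both $\mu'$ and $\mu_s$ lie stochastically between $\mu_{s-\delta}$ and $\mu_{s+\delta}$. Put $\bar m(s)=\mathbb E_{\mu_s}M/n$. Coupling the four laws of each coordinate by quantiles gives
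$$\mathbb E_{\mu'}Y-\mathbb E_{\mu_s}Y\le n\big(\bar m(s+\delta)-\bar m(s-\delta)\big).$$
Therefore
$$\frac1n\sum_v\|\tau_v-(\mu_s)_v\|_{\rm TV}\le\frac\varepsilon\delta+\bar m(s+\delta)-\bar m(s-\delta).$$
The function $\bar m$ is nondecreasing with values in $[1,r]$. So the last difference has integral at most $2\delta(r-1)$ over $s\in\mathbb R$. Take $\delta=2\varepsilon/\gamma$ and apply Markov's inequality at level $\gamma/2$. ∎

## 6. Proof of Theorem 5

Fix $g$, and let $S$ be the set of vertices of $G_n$ on cycles shorter than $g$. Local convergence to a tree gives $\mathbb E|S|=o(n)$. Letting $g\to\infty$ in Theorems 1 and 3, it suffices to study $\frac1n\mathbb E\log Z_B$.

Local limits of uniformly rooted finite marked graphs are *unimodular* [AL], meaning that
$$\mathbb E\sum_{v\sim o}f(T,o,v)=\mathbb E\sum_{v\sim o}f(T,v,o)\tag8$$
for every measurable $f$ that is nonnegative or integrable.

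### 6.1 The functional of the vertex beliefs

For laws $p,p'$ on the alphabet, define
$$U_v(p)=\mathbb E_p\log\psi_v+H(p),\qquad K_e(p,p')=\max_\tau\big[\mathbb E_\tau\log\psi_e-I(\tau)\big],$$
where $\tau$ ranges over the couplings of $p$ and $p'$. Both are continuous in the laws and the weights, and $|K_e|\le\|\log\psi_e\|_\infty$. On a finite graph,
$$\log Z_B=\max_p\Big[\sum_vU_v(p_v)+\sum_{uv}K_{uv}(p_u,p_v)\Big].\tag9$$
For beliefs $(p_v)$ on $T$, set
$$\Psi(p)=\mathbb E\Big[U_o(p_o)+\frac12\sum_{v\sim o}K_{ov}(p_o,p_v)\Big].$$
Call $p$ a *rule* if $p_v=p(T,v)$ for a measurable function of the rooted marked tree. We also allow random beliefs, provided that the tree decorated with them satisfies (8).

**Lemma 10.** *For any alphabet, every rule satisfies $\Psi(p)\le\liminf\frac1n\mathbb E\log Z_B(G_n)$.*

*Proof.* If $p$ is continuous on the space of rooted marked graphs, use it in (9). Local convergence and uniform integrability give the claim.

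A measurable $p$ is an almost sure limit of continuous functions. By (8), this convergence also holds almost surely at the neighbours of $o$. Dominated convergence finishes the proof. ∎

**Lemma 11.** *For any alphabet, let $m$ solve the BP equations on $T$, and let $p_v\propto\psi_v\prod_{u\sim v}\hat m_{u\to v}$. If the tree decorated by $m$ is unimodular, then $\Psi(p)=\Phi(m)$.*

*Proof.* The BP equations give $p_o=m_{o\to v}\hat m_{v\to o}/z_{ov}$. So
$$\tau_{ov}(x,x')=\psi_{ov}(x,x')\,m_{o\to v}(x)\,m_{v\to o}(x')/z_{ov}$$
is a coupling of $p_o$ and $p_v$. It is optimal in $K_{ov}$, because on couplings the objective is a constant minus the relative entropy with respect to $\tau_{ov}$. Substitution gives
$$U_o(p_o)=\log z_o-\sum_{v\sim o}\mathbb E_{p_o}\log\hat m_{v\to o},$$
$$K_{ov}(p_o,p_v)=-\log z_{ov}+\mathbb E_{p_o}\log\hat m_{v\to o}+\mathbb E_{p_v}\log\hat m_{o\to v}.$$
The terms involving $\hat m$ are bounded by $\|\log\psi_{ov}\|_\infty$, and they cancel in $\Psi$ by (8). ∎

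### 6.2 Two states

Identify a law on $\{1,2\}$ with its mass at $2$. For $p,p'\in(0,1)$, the optimal coupling in $K_e$ is unique and positive, because entropy is strictly concave and has infinite slope at zero. The first-order condition says that it has the same cross-ratio as $\psi_e$. Hence
$$\tau(x,x')\propto\psi_e(x,x')\,m(x)\,m'(x')\tag{10}$$
for unique probability vectors $m,m'$. Differentiating the optimal value gives
$$\partial_pK_e=\log\frac{\hat m'(2)}{\hat m'(1)},\qquad \partial_p\partial_{p'}K_e=\frac{(\tau_{12}\tau_{21})^{-1}-(\tau_{11}\tau_{22})^{-1}}{\sum_{x,x'}\tau_{xx'}^{-1}}\ge0.\tag{11}$$
The sign follows from attractiveness. Thus $K_e$ is supermodular, as is known from [KKL, WJ].

By (11), $K_e$ is also $2\|\log\psi_e\|_\infty$-Lipschitz in each argument. Comparing with the slope of $H$, every maximizer of (9) satisfies
$$\Big|\log\frac{p_v}{1-p_v}\Big|\le2\Lambda_v.\tag{12}$$
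This is a two-state form of the interiority theorem of [KTT].

The next lemma shows that information beyond the limiting tree cannot improve the Bethe functional.

**Lemma 12.** *Let $(T,o,P)$ be unimodular, with random beliefs $P_v\in[0,1]$. Let $p^t(T,o)$ be the $t$-quantile of the conditional law of $P_o$ given $(T,o)$. Then*
$$\Psi(P)\le\int_0^1\Psi(p^t)\,dt.$$

*Proof.* The vertex terms on the two sides are equal. For the edge terms, consider the finite measure $f\mapsto\mathbb E\sum_{v\sim o}f(T,o,v,P)$.

Under this measure, the conditional law of $P_o$ given $(T,o,v)$ has quantiles $p^t(T,o)$. This is because a test function of $(T,o,v)$, summed over $v\sim o$, is a function of $(T,o)$. By (8), the conditional law of $P_v$ has quantiles $p^t(T,v)$.

Among all couplings of two laws on $[0,1]$, the quantile coupling maximizes the expectation of a continuous supermodular function [T]. Apply this to $K_{ov}$, conditionally on $(T,o,v)$. ∎

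**Existence of the limit.** Decorate $G_n$ with a measurably chosen maximizer of (9). The new marks lie in a compact set. So there is a subsequence that realizes $\limsup\frac1n\mathbb E\log Z_B$ and along which the decorated graphs converge to a unimodular $(T,o,P)$. By uniform integrability and Lemmas 12 and 10,
$$\limsup\frac1n\mathbb E\log Z_B=\Psi(P)\le\int_0^1\Psi(p^t)\,dt\le\liminf\frac1n\mathbb E\log Z_B .$$
Hence the limit $\varphi$ exists, and almost every $p^t$ maximizes $\Psi$ among rules. The bound (12) passes to $P$ and to its quantiles. Fix a maximizing rule $p$ that satisfies (12).

**The maximizer comes from a BP fixed point.** Define $m_{u\to v}$ and $m_{v\to u}$ by applying (10) to $(p_u,p_v)$. Let $\zeta(T,o)$ be bounded, measurable and supported on $\{\Lambda_o\le C\}$ for some $C$. By (12), $p+s\zeta$ is a rule for small $|s|$. By (11) we may differentiate $\Psi$ under the expectation. Using (8),
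$$0=\mathbb E\Big[\zeta(T,o)\Big(\log\frac{\psi_o(2)}{\psi_o(1)}-\log\frac{p_o}{1-p_o}+\sum_{v\sim o}\log\frac{\hat m_{v\to o}(2)}{\hat m_{v\to o}(1)}\Big)\Big].$$
Since $\zeta$ is arbitrary, the law $p_o$ is almost surely proportional to $\psi_o\prod_{v\sim o}\hat m_{v\to o}$. By (10), it is also proportional to $m_{o\to v}\hat m_{v\to o}$ for each $v\sim o$. Dividing gives the BP equations at $o$, and (8) extends them to every vertex.

Lemma 11 now gives $\Phi(m)=\varphi$. By Lemmas 10 and 11, no BP fixed point has a larger value.

### 6.3 The Potts model

By Theorem 3, both $\frac1n\mathbb E\log Z^P$ and $\frac1n\mathbb E\log Z_B^P$ converge to the limit $\varphi$ of the reduction (1). By Lemmas 10 and 11, every Potts BP fixed point has $\Phi\le\varphi$.

Let $m$ be a maximizing fixed point of (1). Put $m^P(1)=m(1)$ and $m^P(x)=m(2)/(q-1)$ for $x\ge2$. Then $\hat m^P(1)=\hat m(1)$, and $\hat m^P(x)=\hat m(2)$ for $x\ge2$. So $m^P$ is a Potts BP fixed point with the same $z_o$ and $z_{ov}$. Hence $\Phi(m^P)=\varphi$. ∎

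## 7. Proof of Theorem 6

The local limit is the Poisson$(c)$ Galton–Watson tree with i.i.d. vertex weights. Let $\varphi$ be the limit given by Theorem 5.

**Every solution has value at most $\varphi$.** Suppose $\mathsf B\pi=\pi$. Place i.i.d. messages of law $\pi$ at depth $k$, directed towards the root, and propagate them by BP. The resulting laws are consistent in $k$, so they define inward messages on the whole tree. BP then determines the outward messages.

Seen from an edge, the two halves of the tree, with their messages towards that edge, are i.i.d. This follows from the Palm property of the Poisson distribution. So the decorated tree is unimodular, and the two messages on an edge are independent with law $\pi$. Let $P^\pi$ be the resulting beliefs. Lemmas 11, 12 and 10 give
$$\mathcal P(\pi)=\Psi(P^\pi)\le\varphi.\tag{13}$$

**Some solution has value $\varphi$.** We combine Theorem 4 with a standard cavity computation (compare [CP2]). Let $g\to\infty$ slowly enough that the error $\varepsilon_n$ in Theorem 4 satisfies $\mathbb E\varepsilon_n\to0$. Put
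$$\delta_n=\max\{(\mathbb E\varepsilon_n)^{1/2},\,n^{-1/2}\},$$
and add an independent field $s$, uniform on $[0,\delta_n]$. This changes $\log Z$ by $o(n)$.

Write $\mu$ for the resulting Gibbs measure. By Theorem 4, its marginals differ from a Bethe maximizer by $o(1)$ on average. By continuity and uniform integrability,
$$\mathbb E\Big[U_o(\mu_o)+\frac12\sum_{v\sim o}K_{ov}(\mu_o,\mu_v)\Big]\to\varphi.\tag{14}$$

Let $\mu'$ be the Gibbs measure on $G_n-o$. Since $\frac d{ds}\mathbb E_{\mu'}M=\operatorname{Var}_{\mu'}M$, we have
$$\mathbb E\operatorname{Var}_{\mu'}M\le n/\delta_n=o(n^2).$$
For indicators $Y_i=1\{X_{v_i}=2\}$, both $\prod_iY_i$ and $\sum_iY_i-\prod_iY_i$ are increasing. FKG and induction therefore give
$$0\le\mathbb E_{\mu'}\prod_iY_i-\prod_i\mathbb E_{\mu'}Y_i\le\sum_{i<j}\operatorname{Cov}_{\mu'}(Y_i,Y_j).$$
Thus the spins at any fixed number of uniform vertices are asymptotically independent under $\mu'$.

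Given $\mu'$, the neighbours of $o$ form a uniform set of asymptotically Poisson size. The law under $\mu$ of the spins outside $o$ is $\mu'$ reweighted by a function of the neighbouring spins. This density is bounded in terms of the degree of $o$.

Let $\pi_n$ and $\pi_n'$ be the empirical laws of the one-site marginals of $\mu$ and $\mu'$. Asymptotic independence has two consequences.

1. For a further uniform vertex $u$, we have $\mu_u-\mu'_u\to0$ in probability. So along a subsequence, $(\pi_n,\pi'_n)$ converges in law to $(\pi,\pi)$ for some random $\pi$.
2. Up to $o(1)$ in probability, the marginals of $o$ and its neighbours are the BP beliefs computed from the incoming messages $\mu'_v$. These messages are asymptotically i.i.d. with law $\pi'_n$.

Because $o$ is uniform, all bounded continuous $f_1,f_2$ satisfy
$$\mathbb E[f_1(\pi_n)f_2(\mu_o)]=\mathbb E[f_1(\pi_n)\,\pi_n(f_2)].$$
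Passing to the limit gives
$$\mathbb E[f_1(\pi)\,(\mathsf B\pi)(f_2)]=\mathbb E[f_1(\pi)\,\pi(f_2)].$$
Hence $\mathsf B\pi=\pi$ almost surely. By the second consequence and (14),
$$\varphi=\mathbb E\,\Psi(P^\pi)=\mathbb E\,\mathcal P(\pi).$$
Together with (13), this shows that $\mathcal P(\pi)=\varphi$ almost surely. ∎

## 8. Remarks

The theorems concern the global Bethe optimum. Other stationary points, including metastable ones returned by a local algorithm, can have errors of order $n$.

The constant in Theorem 1 has not been optimized. Disjoint cycles suggest that the sharp inequality for girth $g$ is $Z\le r^{n/g}Z_B$. I have not proved this.

## References

- [AL] D. Aldous, R. Lyons. Processes on unimodular random networks. *Electron. J. Probab.* 12 (2007).
- [AR] N. Anari, A. Rezaei. A tight analysis of Bethe approximation for permanent. FOCS 2019.
- [BBC] F. Bencs, M. Borbényi, P. Csikvári. Random cluster model on regular graphs. arXiv:2205.06565.
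- [C] S. Chatterjee. Absence of replica symmetry breaking in the random field Ising model. *Comm. Math. Phys.* 337 (2015).
- [CH] V. H. Can, R. van der Hofstad. Random cluster models on random graphs. arXiv:2503.17636.
- [CP1] A. Coja-Oghlan, W. Perkins. Bethe states of random factor graphs. *Comm. Math. Phys.* 366 (2019).
- [CP2] A. Coja-Oghlan, W. Perkins. Belief propagation on replica symmetric random factor graph models. *Ann. Inst. Henri Poincaré D* 5 (2018).
- [DM] A. Dembo, A. Montanari. Ising models on locally tree-like graphs. *Ann. Appl. Probab.* 20 (2010).
- [DMS] A. Dembo, A. Montanari, N. Sun. Factor models on locally tree-like graphs. *Ann. Probab.* 41 (2013).
- [DMSS] A. Dembo, A. Montanari, A. Sly, N. Sun. The replica symmetric solution for Potts models on $d$-regular graphs. *Comm. Math. Phys.* 327 (2014).
- [FKG] C. Fortuin, P. Kasteleyn, J. Ginibre. Correlation inequalities on some partially ordered sets. *Comm. Math. Phys.* 22 (1971).
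- [JKR] V. Jain, F. Koehler, A. Risteski. Mean-field approximation, convex hierarchies, and the optimality of correlation rounding. STOC 2019.
- [KKL] F. Korč, V. Kolmogorov, C. Lampert. Approximating marginals using discrete energy minimization. Technical report, IST Austria, 2012.
- [KTT] Y. Khoo, T. Tang, K.-C. Toh. A Bregman ADMM for Bethe variational problem. arXiv:2502.04613.
- [LY] J. Liu, Y. Yin. Approximating #BIS in $\exp(\widetilde O(n^{1/3}))$ time. arXiv:2611.06657.
- [Mo] A. Montanari. Estimating random variables from random sparse observations. *Eur. Trans. Telecommun.* 19 (2008).
- [MR] A. Montanari, M. Ren. Free energy of Ising models under a spectral condition. arXiv:2608.06500.
- [P] Optimal girth-dependent bounds for the Bethe approximation of the permanent. arXiv:2609.02017.
- [R1] N. Ruozzi. The Bethe partition function of log-supermodular graphical models. NIPS 2012; arXiv:1202.6035.
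- [R2] N. Ruozzi. Beyond log-supermodularity: lower bounds and the Bethe partition function. UAI 2013; arXiv:1309.6859.
- [SS] A. Sly, N. Sun. Counting in two-spin models on $d$-regular graphs. *Ann. Probab.* 42 (2014).
- [T] A. Tchen. Inequalities for distributions with given marginals. *Ann. Probab.* 8 (1980).
- [V] P. Vontobel. Counting in graph covers: a combinatorial characterization of the Bethe entropy function. *IEEE Trans. Inform. Theory* 59 (2013).
- [WJ] A. Weller, T. Jebara. Approximating the Bethe partition function. UAI 2014.
- [YFW] J. Yedidia, W. Freeman, Y. Weiss. Constructing free-energy approximations and generalized belief propagation algorithms. *IEEE Trans. Inform. Theory* 51 (2005).
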